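# Exact constants and tail exponents for the roughness and facets of the random-cluster droplet

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $q\ge1$ and $0<p<p_c(q)$, and let $P$ be the random-cluster measure on $\mathbb Z^2$. Let $\Gamma_0$ be the outermost open circuit surrounding the origin. Let $A_n$ be the event that $\Gamma_0$ encloses area at least $n^2$, and put $P_n=P(\cdot\mid A_n)$.

The *maximum local roughness* MLR is the largest distance from a vertex of $\Gamma_0$ to $\partial\operatorname{conv}\Gamma_0$. The *maximum facet length* MFL is the length of the longest side of $\operatorname{conv}\Gamma_0$.

**Previous results.** Following work of Alexander [A] and Uzun and Alexander [UA], Hammond [H1, H2, H3] proved that, with $P_n$-probability tending to one,
$$\mathrm{MLR}\asymp n^{1/3}(\log n)^{2/3},\qquad \mathrm{MFL}\asymp n^{2/3}(\log n)^{1/3}.$$
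The main theorem of [H2] states that for every $\epsilon>0$ there is $\delta>0$ with
$$P_n\big(\mathrm{MLR}<\delta n^{1/3}(\log n)^{2/3}\big)\le \exp(-n^{1/13-\epsilon}).\tag{1}$$
For MFL, the lower-tail bound proved there is polynomial. For large $t$, [H1] bounds the probabilities that MLR and MFL exceed $t$ times their scales by $n^{-ct^{6/5}}$ and $n^{-ct^{3/2}}$ respectively.

Hammond conjectured that both normalised quantities converge in probability to constants [H1, Conjecture 1], and raised the problem of improving (1) [H2, §5.2]. D'Alimonte and Panis [DP] later obtained the orders of magnitude, again up to constants, for an area-constrained oriented walk. I know of no sharper results for the droplet.

**New result.** We prove the conjecture, identify both constants, and determine the exact exponents of both tails. Let
$$\xi(z)=-\lim_{j\to\infty}j^{-1}\log P(0\leftrightarrow\lfloor jz\rfloor),\qquad K=\{t:\ t\cdot z\le\xi(z)\text{ for all }z\}.$$
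Let $\rho_{\min}$ and $\rho_{\max}$ be the extreme radii of curvature of the Wulff shape $K$, and let $|K|$ be its area. Put
$$d_R=\Big(\frac{3}{128\,\rho_{\min}|K|^{1/2}}\Big)^{1/3},\qquad d_F=2\Big(\frac{\rho_{\max}}{|K|}\Big)^{1/3}.$$

**Theorem.** *Let $U$ be either of the random variables*
$$\Big(\frac{\mathrm{MLR}}{d_R\,n^{1/3}(\log n)^{2/3}}\Big)^{3/2},\qquad \Big(\frac{\mathrm{MFL}}{d_F\,n^{2/3}(\log n)^{1/3}}\Big)^{3}.$$
*Then, as $n\to\infty$,*
$$P_n(U\le\beta)=\exp\big(-n^{(1-\beta)/3+o(1)}\big)\qquad\text{for each }\beta\in(0,1),\tag{2}$$
$$P_n(U\ge\beta)=n^{-(\beta-1)/3+o(1)}\qquad\text{for each }\beta>1.\tag{3}$$
*In particular, in $P_n$-probability,*
$$\frac{\mathrm{MLR}}{n^{1/3}(\log n)^{2/3}}\to d_R,\qquad \frac{\mathrm{MFL}}{n^{2/3}(\log n)^{1/3}}\to d_F .$$

Thus $1/13$ in (1) can be replaced by $1/3$ and by nothing larger, and the same holds for MFL. We do not treat conditioning on the exact area.

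**Method and credit.** We condition on the cluster outside a short macroscopic arc, cut at Hammond's regeneration sites. We represent the arc as a random walk by adapting the factorisation of Ott and Velenik [OV], in the monotone form of [AOV, §7]. We then remove the area constraint by an inhomogeneous exponential tilt, an idea used in [DH, HI].

The main point is that the tilt changes the probabilities of local events by only an arbitrarily small power of $n$ (Proposition 7). The constants then come from two variational problems (Lemmas 9 and 10). The lower bound in (2) comes from repairing every rough spot of a typical droplet (Section 8).

## 2. Results used

Write $z^\perp$ for the rotation of $z$ by $\pi/2$, and $z\wedge z'=z^\perp\cdot z'$. A *graph* means a finite connected subgraph of $\mathbb Z^2$, viewed also as a subset of the plane. Its weight is $w(G)=P(G\text{ is an open cluster})$.

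We use the FKG inequality, finite energy, the domain Markov property, and the standard consequence of FKG that $P(0\leftrightarrow z)\le e^{-\xi(z)}$. Lattice symmetry gives $K^\perp=K$. The following three results hold for all $p<p_c(q)$, by [BD].

**(I1)** [CIV, Theorems A and B]. The norm $\xi$ is analytic away from $0$. The curve $\partial K$ is analytic and has strictly positive curvature.

**(I2)** [CIV, §§1.2.1–1.2.2]. Fix $t\in\partial K$. Let $Y$ be a closed cone with axis $t$ whose half-aperture is less than, but sufficiently close to, $\pi/2$. For a graph $G\ni 0,z$, call a vertex $z'$ a *cone point* of $(G,0,z)$ if
$$G\subset(z'-Y)\cup(z'+Y),\qquad 0\in z'-Y,\qquad z\in z'+Y.$$
The graphs $G\ni0,z$ with no cone point have total weight at most $Ce^{-t\cdot z-c|z|}$. (This follows from the decomposition (1.3)–(1.4) of [CIV]. Enlarging their cone only weakens the statement.)

**(I3)** [H1, Proposition 1; H3, Theorem 1.2]. Put $r=n/|K|^{1/2}$. Let $\operatorname{cen}\Gamma_0$ be the lattice point $z$ minimising the Hausdorff distance from $\Gamma_0$ to $z+r\partial K$, with ties broken lexicographically. Let $\mathcal C$ be the cluster containing $\Gamma_0$.

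For certain constants $c_0,q_0>0$, call a vertex $z$ of a graph a *regeneration site* if the part of the graph within angle $c_0$ of $z$, as seen from $0$, lies in the double cone with apex $z$, axis $z^\perp$ and half-aperture $\pi/2-q_0$. For each fixed $\delta>0$, the following hold outside events of probability $e^{-c(\delta)n}$.

- Under $P_n$, the minimal Hausdorff distance is at most $\delta n$, and $\Gamma_0$ surrounds $\operatorname{cen}\Gamma_0$.
- Under $P_n(\cdot\mid\operatorname{cen}\Gamma_0=0)$, the same distance bound holds, and every sector of angle $\delta$ contains a regeneration site of $\mathcal C$.

The last assertion is the centred form of [H3, Theorem 1.2]. It follows from the printed form because $P_n(\operatorname{cen}\Gamma_0=0)\ge cn^{-2}$.

**Charts.** Fix $k\in\partial K$. Let $e$ be the counterclockwise unit tangent at $k$, let $f=e^\perp$ be the inward normal, and let $\rho$ be the radius of curvature. At $t=k^\perp\in\partial K$ the outward normal is $e$ and the radius of curvature is again $\rho$. Fix $Y$ as in (I2), with half-aperture greater than $\max(\pi/4,\pi/2-q_0/2)$.

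We use the coordinates
$$x(z)=\frac{t\cdot z}{t\cdot e},\qquad y(z)=f\cdot z,$$
which preserve area and orientation. The words "abscissa", "vertical" and "above" refer to them. Near $rk$, the set $rK$ lies above the graph of a convex function whose slope at $x=0$ is $0$ and whose second derivative there is $1/(\rho r)$.

We choose $\varepsilon$ small, then $\delta$ small, then $n$ large. Constants in $O(\varepsilon)$ and $O(\sqrt\varepsilon)$ may depend on the chart and on fixed levels such as $\beta$, but not on $\varepsilon,\delta,n$. Other constants may depend on $\varepsilon$ and $\delta$ unless we say otherwise.

## 3. A random-walk representation

For finite $A\subset\mathbb Z^2$, let $F_A$ be the event that all edges meeting $A$ are closed. Closing the edges of $G$ gives
$$w(G)=\big(\tfrac p{1-p}\big)^{|E(G)|}q^{1-|V(G)|}P(F_{V(G)}).\tag{4}$$
Put $\langle A,A'\rangle=\sum_{z\in A,\,z'\in A'}e^{-\xi(z-z')}$.

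**Lemma 1.** *If $A,A',A''$ are finite and $A\cap A'=\emptyset$, then*
$$e^{-C\langle A,A'\rangle}\le\frac{P(F_A\mid F_{A''})}{P(F_A\mid F_{A'\cup A''})}\le1.$$

*Proof.* The measure $P(\cdot\mid F_S)$ decreases stochastically in $S$, which gives the upper bound.

Under $P(\cdot\mid F_{A''})$, reveal the clusters of $A'$, with vertex set $S\supset A'$. If $S\cap A=\emptyset$, the conditional probability of $F_A$ is $P(F_A\mid F_{S\cup A''})\ge P(F_A\mid F_{A'\cup A''})$. The ratio is therefore at least $P(A\not\leftrightarrow A')$. By FKG, this is at least $\prod_{z\in A,z'\in A'}(1-e^{-\xi(z-z')})$. ∎

Since $t\cdot z\ge c|z|$ on $Y$, we have
$$\langle A,A'\rangle\le Ce^{-cd}\qquad\text{if } A\subset z+Y,\ \ A'\subset z'-Y,\ \ t\cdot(z-z')=d\ge0.\tag{5}$$

A *piece* with displacement $X=X(\gamma)\ne0$ is a graph $\gamma$ that contains the vertices $0,X$ and lies in the *diamond* $Y\cap(X-Y)$. Its diameter is at most $C|X|$. The concatenation $\gamma\circ\gamma'=\gamma\cup(X(\gamma)+\gamma')$ is again a piece.

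Call $(G,0,z)$ *irreducible* if it has no cone point other than possibly $0$ and $z$. Every piece is uniquely a concatenation of irreducible pieces. Define
$$W(\gamma)=e^{t\cdot X}\big(\tfrac p{1-p}\big)^{|E(\gamma)|}q^{1-|V(\gamma)|}P(F_{V(\gamma)\setminus\{0\}})\asymp e^{t\cdot X}w(\gamma).$$
Lemma 1 and (5) give
$$1\le \frac{W(\gamma\circ\gamma')}{W(\gamma)W(\gamma')}\le C,\qquad \sum_{X(\gamma)=z}W(\gamma)\le Ce^{t\cdot z-\xi(z)}\le C.\tag{6}$$

**Lemma 2.** *There is a probability measure $Q$, positive on every piece, under which $|X|$ has an exponential moment and*
$$W(\gamma)=2\sum_{j\ge1}\ \sum_{\gamma_1\circ\dots\circ\gamma_j=\gamma}\ \prod_{i}Q(\gamma_i).\tag{7}$$
*Put $\Lambda(s)=\log Q(e^{s\cdot X})$. If $s$ is small and $t+s\in\partial K$, then $\Lambda(s)=0$ and $\nabla\Lambda(s)$ is a nonzero outward normal to $K$ at $t+s$. Writing $\nabla\Lambda(0)=\mu e$, we have*
$$\operatorname{Var}_Q(y(X))=\mu/\rho.\tag{8}$$

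*Proof. Step 1: irreducible graphs.* The bound in (I2) also holds for irreducible $(G,0,z)$. Indeed, adding all edges of $[-1,1]^2$ and $z+[-1,1]^2$ leaves no cone point. This map is boundedly many-to-one and changes weights by a bounded factor.

*Step 2: factorisation.* Let $\gamma$ have $m$ irreducible factors, with vertex sets $V_1,\dots,V_m$, the initial vertex of each being omitted. For $0\le j<i$ put
$$\pi_{i,j}=P(F_{V_i}\mid F_{V_{i-1}\cup\dots\cup V_{i-j}}),\qquad \pi_{i,-1}=0.$$
Then
$$P(F_{V(\gamma)\setminus\{0\}})=\prod_i\pi_{i,i-1}=\sum_{R_1,\dots,R_m}\prod_i(\pi_{i,R_i}-\pi_{i,R_i-1}),$$
where $0\le R_i<i$. All terms are nonnegative.

Call $j\in\{1,\dots,m-1\}$ a *cut* if $i-R_i>j$ for every $i>j$. Each term factorises at its cuts. Let $Q_0(\gamma)$ be the contribution to $W(\gamma)$ of the terms with no cut. Then $W(\gamma)$ is the sum of $\prod_i Q_0(\gamma_i)$ over all factorisations of $\gamma$ into pieces.

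*Step 3: exponential tails.* The ratio $Q_0(\gamma)/W(\gamma)$ is the probability of no cut when the $R_i$ are independent with distribution functions $\pi_{i,j}/\pi_{i,i-1}$. By Lemma 1 and (5), these are at least $\exp(-Ce^{-cj})$.

Put $D_j=\max_{i>j}(R_i-i+j+1)$, so that cuts are the zeros of $D$. Reveal the $R_i$ from right to left. If $D_j=d>0$, then $D_{j-d}$ depends only on the next $d$ variables. It is dominated by $D_*=\sup_{i\ge0}(R'_i-i)$, where the $R'_i$ are i.i.d. with distribution function $\exp(-Ce^{-cj})$, $j\ge 0$. The variable $D_*$ has an exponential tail and an atom at $0$, so $E[e^{\theta D_*};D_*>0]<1$ for small $\theta>0$. Hence the distance to the first cut has an exponential tail, and $Q_0(\gamma)\le Ce^{-cm}W(\gamma)$.

Now sum $Q_0$ over pieces with displacement $z$. By (6), those with $m\ge\eta|z|$ contribute at most $Ce^{-c\eta|z|}$. By (6) and Step 1, the others contribute at most $e^{-c|z|}\sum_{m<\eta|z|}C^m$. Taking $\eta$ small shows that $\hat Q_0(s)=\sum_\gamma Q_0(\gamma)e^{s\cdot X}$ is finite near $0$.

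*Step 4: normalisation.* We have $\sum_\gamma W(\gamma)e^{s\cdot X}=\sum_{j\ge1}\hat Q_0(s)^j$. By (6), this is finite when $t+s\in\operatorname{int}K$.

Conversely, suppose it is finite and $s$ is small. Cut each reducible $(G,0,z)$ at its first and last cone points other than $0,z$. The two end parts are irreducible, and the weights factorise up to a constant by Lemma 1 and (5). Step 1 then gives $\sum_z e^{(t+s)\cdot z}P(0\leftrightarrow z)<\infty$, so $t+s\in K$. By continuity, near $0$ we have $\hat Q_0=1$ on $\partial K-t$, with $\hat Q_0<1$ inside.

Let $Q$ be the law of a concatenation of $j$ independent $Q_0$-pieces, where $j\ge1$ has probability $2^{-j}$. This law charges every piece. It satisfies (7) because $m$ factors can be grouped consecutively in $2^{m-1}$ ways. Its transform is $\hat Q_0/(2-\hat Q_0)$, and its tilted means are nonzero because $t\cdot X>0$.

Finally, differentiating $\Lambda=0$ twice along $\partial K$ gives $f\cdot\Lambda''(0)f=\mu/\rho$. ∎

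Write $Q_s=e^{s\cdot X}Q$ when $s$ is small and $t+s\in\partial K$. The interior of $Y$ contains a lattice unit vector $e_*$. Hence, for some $z_0$, each of $z_0$, $z_0+e_*$ and $z_0+e_*^\perp$ is the displacement of a piece. Uniformly in small $s$, it follows that
$$|Q_s(e^{\mathrm i\theta\cdot X})|\le e^{-c|\theta|^2},\qquad\theta\in[-4,4]^2.\tag{9}$$

**Lemma 3.** *Let $z\in\mathbb Z^2$ be large, with direction close to $e$. The pieces with displacement $z$ that lie within $C|z|^{1/2}\log|z|$ of $[0,z]$ have total $W$-weight at least $c|z|^{-1}e^{t\cdot z-\xi(z)}$.*

*Proof.* Choose $t+s\in\partial K$ with $(t+s)\cdot z=\xi(z)$, so that $\nabla\Lambda(s)$ is parallel to $z$. Take $\lfloor |z|/|\nabla\Lambda(s)|\rfloor$ independent $Q_s$-pieces. By the local limit theorem, which is uniform in $s$ by (9), their displacements sum to $z$ with probability at least $c/|z|$. By Bernstein's inequality, they leave the stated neighbourhood with probability at most $e^{-c\log^2|z|}$. Now apply (7). ∎

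Define the *area* $\mathcal A(\gamma)$ as the maximum of $\frac12\int z\wedge dz$ over self-avoiding paths in $\gamma$ from $0$ to $X(\gamma)$. Suppose that $\gamma$ lies within vertical distance $d$ of the graph of a function $\psi$ joining its endpoints, and let $\psi_0$ describe the chord. By Green's formula,
$$\Big|\mathcal A(\gamma)-\int(\psi_0-\psi)\,dx\Big|\le d\,x(X).\tag{10}$$
In particular, $|\mathcal A(\gamma)|\le C|X|^2$. With $X_i=X(\gamma_i)$ and $S_i=X_1+\dots+X_i$, we also have
$$\mathcal A(\gamma_1\circ\dots\circ\gamma_j)=\tfrac12\sum_{i\le j}S_{i-1}\wedge X_i+\sum_{i\le j}\mathcal A(\gamma_i).\tag{11}$$

## 4. Reduction to one arc

Let $\mathcal R_\delta=(1+\delta)rK\setminus(1-\delta)rK$. A graph $G$ is *round* if $G\subset\mathcal R_{1/10}$ and $G$ contains a circuit around $0$ enclosing area at least $n^2$. Write $\Gamma(G)$ for its outermost circuit around $0$. A round graph is *good* if it lies in $\mathcal R_\delta$ and has a regeneration site in every sector of angle $\delta$.

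A *shape* $[G]$ is a translation class of graphs. It is round, or good, if it has such a representative. We regard $P_n$ also as the law of $[\mathcal C]$. Then
$$P_n(\mathrm{Good}^c)\le e^{-cn},\qquad P_n([G])\asymp \frac{n^2w(G)}{P(A_n)}\quad\text{for round }G.\tag{12}$$

For the first claim, apply (I3) with $\delta_1\ll\delta$. Translating the centre to $0$ costs a factor $O(n^2)$. Regeneration sites lie on $\Gamma_0$, and their cones confine the whole cluster to within $O(\delta_1n)$ of $r\partial K$.

For the second claim, note that $|\mathcal R_{1/10}|<n^2$. A circuit in $G$ enclosing area at least $n^2$ therefore surrounds the hole of the annulus. So on $A_n\cap\{[\mathcal C]=[G]\}$, the circuit $\Gamma_0$ is a translate of $\Gamma(G)$. There are $\asymp n^2$ translates surrounding $0$. Given that the corresponding translate of $G$ is a cluster, the remaining configuration is dominated by $P$. Another circuit then surrounds it with probability $o(1)$.

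**Replacing a piece.** Let $G=G_0\cup(u+\gamma)$ be round, where $\gamma$ is a piece and $v=u+X(\gamma)$. Suppose that the diamond of $u+\gamma$ lies in $\mathcal R_{1/10}$, and that the part of $G_0$ within distance $\sqrt n$ of this diamond lies in $(u-Y)\cup(v+Y)$. Replace $\gamma$ by a piece $\gamma'$ with the same displacement, obtaining $G'$. Apply (4), (5) and Lemma 1 with $A=V(u+\gamma)\setminus\{u\}$, and likewise for $\gamma'$. This gives
$$w(G')/w(G)\asymp W(\gamma')/W(\gamma).\tag{13}$$

**Fibres.** Let $\mathbb B$ be the ball of radius $\sqrt\varepsilon\, r$ about $rk$. The *core* of the chart is $\mathbb B\cap\{|x|\le\varepsilon r/2\}$.

Represent a good shape by the graph $G$ whose vertex maximising $y$, with ties broken lexicographically, is at a fixed lattice point nearest to $-rk$. By (I1), this representative differs from a good one by a translation of size $O(\sqrt\delta\,r)$. For small $\delta$ it therefore lies in $\mathcal R_{\varepsilon^5/2}$.

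Call a vertex $z\in G\cap\mathbb B$ a *local cone point* if $G\cap\mathbb B\subset(z-Y)\cup(z+Y)$. By the choice of $Y$, the translated regeneration sites in $\mathbb B$ are local cone points. Let $u$ and $v$ be the first and last local cone points with $|x|\le\varepsilon r$. Their abscissae are $\mp\varepsilon r+O(\sqrt\delta\,r)$.

The part of $G\cap\mathbb B$ between $u$ and $v$ is $u+\gamma$ for a piece $\gamma$ with displacement $X=v-u$. Let $G_0$ be the union of the remaining edges. For any piece $\gamma'$ with displacement $X$, consider $G'=G_0\cup(u+\gamma')$.

The set $G_0$ misses the ray from $0$ through $k$. So a circuit of $G'$ around $0$ consists of a path in $u+\gamma'$ from $u$ to $v$ and a path in $G_0$ back to $u$. Signed areas add, and hence $G'$ is round exactly when $\mathcal A(\gamma')\ge a$, where $a$ depends only on $G_0$. The shapes of these round graphs form a *fibre*.

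Replacing $\gamma$ changes neither the vertex maximising $y$ nor the local cone points outside $(x(u),x(v))$. Each shape in a fibre thus determines $u$, $v$ and $G_0$, so distinct fibres are disjoint. By (12) and (13), $P_n$ conditioned on a fibre is comparable, up to constant factors, with the probability measure
$$\nu(\gamma')\propto W(\gamma')\,\mathbf 1\{X(\gamma')=X,\ \mathcal A(\gamma')\ge a\}.$$
The fibres cover all good shapes, so we have proved the following.

**Proposition 4.** *For every set $E$ of shapes,*
$$c\inf_{\rm fibres}\nu(E\cup\mathrm{Good}^c)-e^{-cn}\ \le\ P_n(E)\ \le\ C\sup_{\rm fibres}\nu(E\cap\mathrm{Good})+e^{-cn}.$$

The good graph that defines a fibre encloses area $n^2+O(\varepsilon^5r^2)$. By (10), in every fibre,
$$|X|=(2+O(\varepsilon))\varepsilon r,\qquad \angle(X,e)=O(\varepsilon),\qquad a=(1+O(\varepsilon))\frac{|X|^3}{12\rho r}.\tag{14}$$
All estimates below are uniform over fibres.

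## 5. Removing the area constraint

Consider a chord of $K$ near $k$, parallel to $X$, of length $b\in[\varepsilon,3\varepsilon]$. It cuts off area $(1+O(\varepsilon))b^3/(12\rho)$. By (14) and the intermediate value theorem, there is
$$\lambda=(1+O(\varepsilon))/r$$
such that one of these chords equals $\lambda X$ and cuts off area $\lambda^2a$.

Let $k(0)$ be the initial point of that chord, and solve
$$k'(\tau)=\lambda\nabla\Lambda(s(\tau)),\qquad s(\tau)=k(\tau)^\perp-t.$$
By Lemma 2, $k(\tau)$ moves counterclockwise along $\partial K$. Put $M(\tau)=(k(\tau)-k(0))/\lambda$. At a time $N=(2+O(\varepsilon))\varepsilon r/\mu$ we have
$$M(N)=X,\qquad \tfrac12\int_0^NM\wedge dM=a.$$
Also, $s(\tau)=s(0)+\lambda M(\tau)^\perp$.

If $S_j=X$, then $j\le\sum_{i\le j}|X_i|\le C_1N$, with $C_1\ge2$ independent of $\varepsilon$. Under $\mathbf P$, let $(\gamma_i)_{i\le C_1N}$ be independent pieces with laws $Q_{s_i}$, where $s_i=s(i)=O(\varepsilon)$. Then $\mathbf EX_i=M'(i)$ and $\mathbf ES_i=M(i)+O(1)$. Put
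$$Z_i=S_i-\mathbf ES_i,\qquad T_j=\sum_{i\le j}s_i\cdot X_i-\int_0^Ns\cdot dM,\qquad\mathcal A_j=\mathcal A(\gamma_1\circ\dots\circ\gamma_j).$$

At most one $j$ has $S_j=X$. By (7), $\nu$ is the law of the concatenation up to that index under the measure
$$\mathcal Z^{-1}\sum_je^{-T_j}\mathbf 1\{S_j=X,\ \mathcal A_j\ge a\}\,d\mathbf P,\tag{15}$$
where $\mathcal Z$ is a normalising constant. We call this measure $\nu$ as well.

**Lemma 5.** *There is a random variable $\Xi\ge1$ such that, with constants independent of $\varepsilon$,*
$$\mathbf P(\Xi>\chi)\le CNe^{-c\chi}\qquad\text{for all }\chi>0,$$
*and on $\{S_j=X\}$,*
$$|T_j-\lambda(\mathcal A_j-a)|\le C\varepsilon\,\Xi,\qquad |j-N|^2\le CN\,\Xi .$$

*Proof.* Let $\Xi$ be the minimum of $N$ and
$$1+\max_i|X_i|+\frac1N\max_i|Z_i|^2+\frac1N\max_j\Big|\sum_{i\le j}Z_{i-1}\wedge(Z_i-Z_{i-1})\Big|.$$
Let $\chi\le N$. The $|X_i|$ have uniform exponential tails, and Bernstein's maximal inequality gives $\mathbf P(\max|Z_i|^2>\chi N)\le Ce^{-c\chi}$.

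The last sum is a martingale. Stop it when $|Z_i|^2$ first exceeds $\chi N$. For a small constant $\theta$, its increments have conditional moment generating function at most $\exp(C\theta^2\chi/N)$ at $\pm\theta/N$. The stopped martingale thus exceeds $\chi N$ in absolute value with probability at most $2e^{-\theta\chi+C\theta^2\chi}$. This proves the tail bound.

Now let $S_j=X$. Then $T_j/\lambda=\sum_{i\le j}M(i)\wedge X_i-2a$. Interpolate $S$ and $Z$ linearly, and put $\Delta=S-M$. Integration by parts gives
$$\int_0^jM\wedge dS-2a=\Big(\tfrac12\int_0^jS\wedge dS-a\Big)-\tfrac12\int_0^j\Delta\wedge d\Delta+\tfrac12\int_N^j(M-X)\wedge dM .$$
Suppose that $\Xi<N$. The terms are estimated as follows.

- The left side is $T_j/\lambda+O(N)$.
- By (11), the bracket is $\mathcal A_j-a+O(\sum_{i\le j}|X_i|^2)=\mathcal A_j-a+O(N\Xi)$.
- The function $\Delta-Z$ is $O(1)$ with derivative $O(\lambda)$. Hence $\int\Delta\wedge d\Delta=\int Z\wedge dZ+O(N)=O(N\Xi)$.
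- The last integral is $O(|j-N|^2)$, and $|j-N|\le C|M(j)-X|\le C(|Z_j|+1)$.

Since $\lambda N=O(\varepsilon)$, both claims follow. If $\Xi=N$, they hold because $T_j/\lambda$, $\mathcal A_j$, $a$ and $|j-N|^2$ are all $O(N^2)$. ∎

**Lemma 6.** *Let $\mathcal I$ be a set of at least $N/2$ indices, and put $(S_{\mathcal I},T_{\mathcal I})=\sum_{i\in \mathcal I}(X_i,s_i\cdot X_i)$. For all $z\in\mathbb Z^2$ and $\tau\in\mathbb R$,*
$$\mathbf P(S_{\mathcal I}=z,\ |T_{\mathcal I}-\tau|\le1)\le CN^{-3/2}.$$
*There is a constant $b_0$ such that, when $(z,\tau)$ is within $O(\sqrt N)$ of the mean,*
$$\mathbf P(S_{\mathcal I}=z,\ |T_{\mathcal I}-\tau|\le b_0)\ge cN^{-3/2}.$$

*Proof.* Since $|s_i-s_j|\asymp\lambda|i-j|$, expanding around the average of the $s_i$ gives
$$\sum_{i\in\mathcal I}|\theta+\omega s_i|^2\asymp N(|\theta|^2+\omega^2).$$
The covariance matrix therefore has eigenvalues of order $N$. By (9), the characteristic function has modulus at most $e^{-cN(|\theta|^2+\omega^2)}$ on $[-\pi,\pi]^2\times[-1,1]$.

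Let $\psi$ be continuous and integrable, with Fourier transform supported in $[-1,1]$. Apply Fourier inversion and rescale by $\sqrt N$. Third moments are uniformly bounded, so Taylor expansion and dominated convergence give
$$\mathbf E[\psi(T_{\mathcal I}-\tau);\,S_{\mathcal I}=z]=\phi(z,\tau)\int\psi+o(N^{-3/2})$$
uniformly. Here $\phi$ is the Gaussian density with the same mean and covariance.

Put $\psi_1(\tau)=(\sin(\tau/4)/(\tau/4))^4$. For the upper bound, use $2\psi_1\ge\mathbf 1_{[-1,1]}$. For the lower bound, use $(1-\tau^2/b_0^2)\psi_1\le\mathbf 1_{[-b_0,b_0]}$, whose integral is positive when $b_0$ is large. ∎

**Proposition 7.** *Fix $D\ge1$. For small $\varepsilon$ the following hold, with the constants in $O(\varepsilon)$ depending on $D$.*

*(a) For every event $E$, $\ \nu(E)\le n^2\,\mathbf P(E)^{1/2}$.*

*(b) If $E$ depends only on a fixed set of $o(n)$ pieces, then $\nu(E)\le n^{O(\varepsilon)}\mathbf P(E)+n^{-D}$.*

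*(c) Let the events $H_i$ depend on disjoint index intervals of length $o(n)$ in $[1,3N/4]$. Suppose that on $H_i$ the walk $Z$ oscillates by at most $\sqrt N$ over the $i$-th interval. Then*
$$\nu\Big(\bigcup_i H_i\Big)\ge n^{-O(\varepsilon)}\min\Big(1,\sum_i\mathbf P(H_i)\Big)-n^{-D}.$$

*Proof.* Choose $\chi_0=C(D)\log n$ with $\mathbf P(\Xi>\chi_0)\le n^{-2D-4}$. Put $\vartheta=C\varepsilon\chi_0$, with $C$ as in Lemma 5, so that $e^{\vartheta}=n^{O(\varepsilon)}$.

For $|j-N|\le\sqrt N$, consider the disjoint events
$$\Omega_j=\{S_j=X,\ \vartheta\le T_j\le\vartheta+2b_0\}.$$
The mean of $(S_j,T_j)$ is $(X,0)+O(\sqrt N)$, so Lemma 6 gives $\mathbf P(\Omega_j)\ge cN^{-3/2}$. On $\Omega_j\cap\{\Xi\le\chi_0\}$ we have $\mathcal A_j\ge a$. Summing over $j$ gives $\mathcal Z\ge n^{-1-O(\varepsilon)}$.

(a) The density in (15) is at most $\mathcal Z^{-1}e^{C\varepsilon\Xi}$, and $\mathbf Ee^{2C\varepsilon\Xi}\le CN$ for small $\varepsilon$. Apply the Cauchy–Schwarz inequality.

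(b) By (a), $\nu(\Xi>\chi_0)\le n^{-D}$. On $\{\Xi\le\chi_0\}$, only $O(\sqrt{N\log n})$ indices $j$ near $N$ contribute to (15), and they have $T_j\ge-\vartheta$. Condition on the pieces that determine $E$, apply Lemma 6 to the other pieces up to $j$, and sum over unit intervals of values of $T_j$. This gives
$$\mathcal Z\,\nu(E,\ \Xi\le\chi_0)\le Ce^{\vartheta}N^{-1}\sqrt{\log n}\ \mathbf P(E).$$
This proves (b). Taking $E$ to be the whole space also gives $\mathcal Z\le n^{-1+O(\varepsilon)}$.

(c) On $H_i$, summation by parts shows that the $i$-th interval contributes $O(\sqrt N)$ to the centred version of $(S_j,T_j)$. Lemma 6 therefore gives, for $i\neq i'$,
$$\mathbf P(\Omega_j\cap H_i)\asymp N^{-3/2}\mathbf P(H_i),\qquad \mathbf P(\Omega_j\cap H_i\cap H_{i'})\le CN^{-3/2}\mathbf P(H_i)\mathbf P(H_{i'}).$$
By the second moment inequality,
$$\mathbf P\Big(\Omega_j\cap\bigcup_i H_i\Big)\ge cN^{-3/2}\min\Big(1,\sum_i\mathbf P(H_i)\Big).$$
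Sum over $j$, discard $\{\Xi>\chi_0\}$, and use $\mathcal Z=n^{-1+O(\varepsilon)}$. ∎

## 6. Local geometry

Put
$$l=r^{2/3}(\log n)^{1/3},\qquad h=r^{1/3}(\log n)^{2/3},\qquad L=n^{2/3}\log n,$$
so that $l^2/r=h$ and $h^2/l=\log n$. Define
$$I_F(\alpha,\rho)=\frac{\alpha^3}{24\rho},\qquad I_R(\alpha,\rho)=\Big(\frac{128\rho\alpha^3}{27}\Big)^{1/2}.$$
The two variables $U$ in the Theorem are
$$3I_R(\mathrm{MLR}/h,\rho_{\min})\qquad\text{and}\qquad 3I_F(\mathrm{MFL}/l,\rho_{\max}).\tag{16}$$

The curve $u+M$ is the graph of a function $g$ with
$$g'=O(\varepsilon),\qquad g''=(1+O(\varepsilon))/(\rho r).$$
Put $\zeta(z)=y(z)-g(x(z))$ and $J=\lceil1/\varepsilon\rceil$.

A *chain* is a sequence of points $z_0,\dots,z_J$, with repetitions allowed, whose abscissae satisfy $x_0\le\dots\le x_J\le x_0+L$. Its *energy* is
$$\mathcal E=\frac\rho2\sum_{i=1}^J\frac{(\zeta(z_i)-\zeta(z_{i-1}))^2}{x_i-x_{i-1}+n^{2/3}}.$$
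The chain is *$I$-heavy* if $\mathcal E\ge I\log n$. Note that changing each increment of $\zeta$ by $O(n^{1/3})$ changes $\sqrt{\mathcal E}$ by $O(1)$.

**Lemma 8.** *Fix $I>0$. Outside an event of $\nu$-probability $e^{-c\log^2n}$, the following hold.*

*(i) Consecutive cone points of $u+\gamma$ are at distance at most $\log^2n$.*

*(ii) All points $z,z'$ of $u+\gamma$ satisfy*
$$|\zeta(z)-\zeta(z')|\le C\big(|x(z)-x(z')|+n^{2/3}\big)^{1/2}\log n.\tag{17}$$

*(iii) The $I$-heavy chains in $u+\gamma$ are covered by $\mathcal N$ sets of diameter $O(L)$, where the integer-valued variable $\mathcal N$ has $\nu$-mean at most $n^{1/3-I+O(\varepsilon)}$.*

*Proof.* Let $g_i$ be the slope of $M'(i)$, and put
$$B_j=\sum_{i\le j}(y-g_ix)(Z_i-Z_{i-1}).$$
Under $\mathbf P$, the increments of $B$ are independent and centred. By (8), their variances are $(1+O(\varepsilon))\mu/\rho$.

Let $\mathcal T$ be the event that $\max|X_i|\le\log^2n$ and that, for all $i<j$,
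$$|Z_j-Z_i|+|B_j-B_i|\le\sqrt{j-i}\,\log n+\log^2n .$$
Bernstein's inequality and Proposition 7(a) give $\nu(\mathcal T^c)\le e^{-c\log^2n}$. We work on $\mathcal T$, where (i) is immediate.

Taylor's formula gives $\zeta(u+S_i)=(y-g_ix)(Z_i)+O(\log^2n)$. Also $g_i-g_{i-1}=O(1/n)$. For $z,z'$ in the pieces numbered $i\le j$, summation by parts therefore gives
$$\zeta(z')-\zeta(z)=B_j-B_i+O\big((j-i)n^{-1/2}\log n+\log^2n\big).$$
Moreover,
$$x(z')-x(z)=(1+O(\varepsilon))\mu(j-i)+O\big(\sqrt{j-i}\,\log n+\log^2n\big).$$
These two estimates imply (ii).

For (iii), take an $I$-heavy chain. Round the numbers of the pieces containing its points down to multiples of $\lfloor n^{2/3}/\log^2n\rfloor$, obtaining $i_0\le\dots\le i_J$. Rounding changes $B$ by $O(n^{1/3})$ and abscissae by $o(n^{2/3})$. The rounded indices lie in one of the *windows* $[mL/\mu,(m+4)L/\mu]$, $m\in\mathbb Z$. The vector $V\in\mathbb R^J$ with coordinates
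$$V_j=\frac{\sqrt\rho\,(B_{i_j}-B_{i_{j-1}})}{(\mu(i_j-i_{j-1})+n^{2/3})^{1/2}}$$
satisfies $|V|^2\ge(2I-O(\varepsilon))\log n$.

Let $\mathcal N$ count the windows that contain rounded indices satisfying this inequality. For fixed indices and $|\theta|\le\log n$,
$$\mathbf Ee^{\theta\cdot V}\le\exp\big((1+O(\varepsilon))|\theta|^2/2\big).$$
Apply Chernoff's bound in each direction of an $\varepsilon$-net of the unit sphere. The inequality then has $\mathbf P$-probability at most $n^{-I+O(\varepsilon)}$.

Each window has only $(\log n)^{O(J)}$ choices of rounded indices, and there are at most $n^{1/3}$ relevant windows. Proposition 7(b), with $D>I$, finishes the proof. ∎

The next lemma is deterministic. Let $\Gamma\subset\mathcal R_{\varepsilon^5}$ be a circuit around $0$. The supporting lines of its convex hull avoid the interior of $(1-\varepsilon^5)rK$. So its facets have length at most $\varepsilon^2r$, and those meeting the core have slope $O(\varepsilon)$. For such facets, length and horizontal extent agree up to a factor $1+O(\varepsilon)$. The same is true of Euclidean and vertical distance to the line of the facet.

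A point is *over* such a facet if it lies in $\Gamma\cap\mathbb B$ and its abscissa is in the range of the facet. Every abscissa in that range is attained, because $\Gamma$ surrounds $0$.

**Lemma 9.** *Fix $\alpha>0$. Consider a facet that meets the core and has horizontal extent $b$.*

*(a) There are two points over it whose abscissae differ by $b/2$ and whose $\zeta$-values differ by at least $b^2/(10\rho r)$. If they satisfy (17), then $b\le L$.*

*(b) If $b\le L$ and the facet has length at least $\alpha l$, then some chain over it is $(I_F(\alpha,\rho)-O(\varepsilon))$-heavy.*

*(c) If $b\le L$ and some point over the facet has distance at least $\alpha h$ from $\partial\operatorname{conv}\Gamma$, then some chain over it is $(I_R(\alpha,\rho)-O(\varepsilon))$-heavy.*

*Proof.* Measure $x$ from the left endpoint of the facet, and put $\kappa=\min g''=(1+O(\varepsilon))/(\rho r)$. Let $\zeta_0$ be the affine function of $x$ that agrees with $\zeta$ at both endpoints. A point $z$ at height $H\ge0$ over the facet satisfies
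$$\zeta(z)-\zeta_0(x)\ge H+\kappa x(b-x)/2.\tag{18}$$

(a) Take $x=b/2$ in (18) and compare $z$ with the two endpoints. If $b>L$, then (17) would give $b^{3/2}\le Cn\log n$, which is false.

(b) Take a chain joining the endpoints with $x_i=ib/J$. Put $\psi_i=\zeta(z_i)-\zeta_0(x_i)$ and $\pi_i=\kappa x_i(b-x_i)/2$, and write $\nabla$ for successive differences. The sequence $\psi-\pi$ is nonnegative and vanishes at both ends, and $\pi$ is concave. Summation by parts gives $\sum\nabla\pi\,\nabla(\psi-\pi)\ge0$. Hence
$$\sum(\nabla\zeta)^2\ge\sum(\nabla\psi)^2\ge\sum(\nabla\pi)^2=\frac{\kappa^2b^4(1-J^{-2})}{12J}.$$
Since $n^{2/3}=o(b/J)$, we obtain $\mathcal E\ge(1-O(\varepsilon))\,b^3/(24\rho r^2)$. Finally, $l^3/r^2=\log n$.

(c) The given point has $H\ge(1-O(\varepsilon))\alpha h$. Use the chain consisting of this point and the two endpoints. Let $b_1,b_2$ be its horizontal increments, and put $d=\sqrt{b_1b_2}$. The left side of (18) is a combination of the two increments of $\zeta$, with coefficients $b_2/b$ and $-b_1/b$. By Cauchy–Schwarz,
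$$(H+\kappa d^2/2)^2\le\frac{2\mathcal E}\rho\Big(\frac{b_1b_2}b+n^{2/3}\Big)\le\frac{\mathcal E}{\rho}\,(d+2n^{2/3}).$$
If $d\le n^{2/3}/\varepsilon$, then $\mathcal E\ge c(\log n)^{4/3}$, which suffices. Otherwise,
$$\mathcal E\ge(1-2\varepsilon)\,\rho\,\min_{d>0}\frac{(H+\kappa d^2/2)^2}{d}=(1-2\varepsilon)\Big(\frac{128\rho^2\kappa H^3}{27}\Big)^{1/2}.$$
Finally, $h^3/r=\log^2n$. ∎

Both rates are attained. Let $\mathcal T_0=\{\max_i|x(Z_i)|\le\varepsilon r/10\}$, and note that $\mathbf P(\mathcal T_0^c)\le e^{-cn}$.

**Lemma 10.** *Fix $\alpha>0$ and $\star\in\{R,F\}$. There are $n^{1/3-o(1)}$ events $H_i$ as in Proposition 7(c), each with*
$$\mathbf P(H_i)\ge n^{-I_\star(\alpha,\rho)-O(\sqrt\varepsilon)},$$
*and with the following property. On $H_i\cap\mathcal T_0\cap\mathrm{Good}$, we have $\mathrm{MLR}\ge(\alpha-O(\sqrt\varepsilon))h$ if $\star=R$, and $\mathrm{MFL}\ge(\alpha-O(\sqrt\varepsilon))l$ if $\star=F$.*

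*Proof.* Define $\varphi$ on $[0,b]$, vanishing at both ends, as follows.

- For $R$, let $b=2(2\rho\alpha/3)^{1/2}$, and let $\varphi$ be the symmetric tent of height $4\alpha/3$.
- For $F$, let $b=\alpha$ and $\varphi(\sigma)=(1+\sqrt\varepsilon)\,\sigma(b-\sigma)/(2\rho)$.

In both cases, $\frac\rho2\int\varphi'^2=I_\star(\alpha,\rho)+O(\sqrt\varepsilon)$.

Divide $[0.45N,0.55N]$ into blocks of $\lfloor bl/\mu\rfloor$ indices. For the block following index $i_0$, put $\tilde y=y-g_{i_0}x$. Let $H$ be the event that, throughout the block, $|X_{i_0+i}|\le\log^2n$ and
$$|x(Z_{i_0+i}-Z_{i_0})|\le n^{2/5},\qquad|\tilde y(Z_{i_0+i}-Z_{i_0})-h\varphi(\mu i/l)|\le\varepsilon h .$$
On $H$, the oscillation of $Z$ over the block is $o(\sqrt N)$.

*The probability of $H$.* Tilt the $i$-th piece of the block by $e^{\theta_i\tilde y(X)}$, where
$$\theta_i=\frac{h\,[\varphi(\mu i/l)-\varphi(\mu(i-1)/l)]}{\operatorname{Var}\tilde y(X_{i_0+i})}=O(h/l).$$
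Under the new law, $\tilde y(Z_{i_0+i}-Z_{i_0})$ has mean $h\varphi(\mu i/l)+O(\log n)$, and $x(Z_{i_0+i}-Z_{i_0})$ has mean $O(h)$. Since $\sqrt l=o(h)$, Kolmogorov's inequality and the exponential tails show that $H$ has probability tending to one.

Under the new law, the log-likelihood ratio has variance $O(\log n)$. By (8), its mean is $(1+O(\varepsilon))\frac\rho2\int\varphi'^2\cdot\log n$. Chebyshev's inequality now gives the bound on $\mathbf P(H)$.

*The geometry.* On $\mathcal T_0$, the block belongs to $u+\gamma$ and lies in the core. Its cone points lie on the circuit $\Gamma$. On $H$, a point of the block at horizontal distance $\sigma l$ from its start has height
$$h\Big(\varphi(\sigma)-\frac{\sigma(b-\sigma)}{2\rho}+O(\varepsilon)\Big)\tag{19}$$
above the chord of the block.

For a good shape, $\operatorname{conv}\Gamma$ contains this chord and $(1-\varepsilon^5)rK$. It therefore contains the parallelogram above the chord with vertical sides of length $cr$.

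For $R$, the height (19) at the middle cone point is $(\alpha+O(\varepsilon))h$. This gives the bound on MLR.

For $F$, the height (19) is positive for $C\sqrt\varepsilon\le\sigma\le b-C\sqrt\varepsilon$, with $C$ independent of $\varepsilon$. All points of $\Gamma\cap\mathbb B$ in this range are thus interior to the convex hull. The facet below the middle of the block must span the whole range. ∎

## 7. Proof of (3) and of the upper bound in (2)

Fix $\beta$, one of the two choices of $U$ with its rate $I_\star$, and a small $\eta>0$. For each $k\in\partial K$, choose $\varepsilon=\varepsilon(k)$ so small that all error terms used below are negligible compared with $\eta$. The arcs of $\partial K$ near $k$ with $|x|<\varepsilon(k)/4$ cover $\partial K$. Take a finite subcover, and include a chart in which $\rho$ has the extreme value appearing in (16). Choose one $\delta$ that is small enough for all these charts.

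**Upper bound in (3).** Let $\alpha$ satisfy $I_\star(\alpha,\rho)=\beta/3$ for the extreme $\rho$. Then $I_\star(\alpha,\rho)\ge\beta/3$ in every chart.

If a good shape has $U\ge\beta$, then the responsible facet or vertex meets the core of some chart. By Lemma 9, either (17) fails in that chart, or the chart has a $(\beta/3-O(\varepsilon))$-heavy chain. Lemma 8, Markov's inequality and Proposition 4 give
$$P_n(U\ge\beta)\le n^{(1-\beta)/3+\eta}.$$

**Lower bound in (3).** In the extreme chart, apply Lemma 10 with $I_\star(\alpha,\rho)=(\beta+\eta)/3$. Then $U>\beta$ on $\bigcup_i H_i\cap\mathcal T_0\cap\mathrm{Good}$, and
$$\sum_i\mathbf P(H_i)\ge n^{(1-\beta)/3-\eta}.\tag{20}$$
For $\beta>1$, Proposition 7(a) and (c), with $D$ large, and Proposition 4 give $P_n(U\ge\beta)\ge n^{(1-\beta)/3-2\eta}$.

**Upper bound in (2).** For $\beta<1$, use the same events. They are independent under $\mathbf P$, so (20) gives
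$$\mathbf P\Big(\mathcal T_0^c\cup\bigcap_i H_i^c\Big)\le e^{-cn}+\exp\big(-n^{(1-\beta)/3-\eta}\big).$$
Propositions 7(a) and 4 yield $P_n(U\le\beta)\le\exp(-n^{(1-\beta)/3-2\eta})$.

## 8. Proof of the lower bound in (2)

Let $0<\beta<1$, and take charts as in Section 7, with $\eta<\beta/10$. Put
$$I=(\beta-\eta)/3,\qquad m=n^{1/3-I+\eta},\qquad L_1=n^{2/3}\log^4n .$$
In this section "heavy" means $I$-heavy.

Let $\mathcal G$ be the set of good shapes such that, in every chart, Lemma 8(i) and (ii) hold and the heavy chains are covered by $m$ sets of diameter $O(L)$. By Lemma 8, Markov's inequality and Proposition 4, $P_n(\mathcal G)\to1$.

Fix a good representative $G$ of each shape in $\mathcal G$, and translate the objects of each chart along with it. We remove the heavy chains of $G$ at a cost of $\exp(-O(m\log^{12}n))$.

**Step 1: where to repair.** Divide the plane by boundedly many rays from $0$ into sectors. Assign a chart to each sector, so that the part of $G$ in that sector lies well inside the core of the chart. Since $mL_1\log n=o(n)$, we can rotate the rays by $o(1)$ so that they are at distance at least $L_1\log n$ from every heavy chain of every chart.

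In each chart, cut the arc at cone points into *stretches* whose horizontal extents lie between $L_1$ and $2L_1$. In each sector, select the stretches of its chart that meet a heavy chain of that chart lying in the sector. There are $O(m)$ selected stretches. Their diamonds have diameter $O(L_1)$ and are at distance at least $\frac12L_1\log n$ from the rays.

**Step 2: repairing a stretch.** Let a selected stretch have endpoints $u',v'$, with abscissae $x_1<x_2$, and put $X'=v'-u'$. Let $\zeta_0$ interpolate $\zeta$ affinely between the endpoints. For a large constant $C_2$, put
$$\varphi(x)=\zeta_0(x)-C_2L_1^{-3/2}(\log n)(x-x_1)(x_2-x).$$
By (17),
$$|\varphi'|\le CL_1^{-1/2}\log n=Cn^{1/3}/L,\qquad\varphi''=O(1/n).\tag{21}$$

Choose a polygon from $u'$ to $v'$ whose vertices are lattice points within $O(1)$ of the graph of $g+\varphi$, with horizontal spacing of order $n^{2/3}/\log^2n$. It has $O(\log^6n)$ side vectors $z_i$. A *repair* is a concatenation of pieces given by Lemma 3, one for each side. Every point $z$ of a repair satisfies
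$$\zeta(z)=\varphi(x(z))+O(n^{1/3}).\tag{22}$$

On the old stretch, $|\zeta-\zeta_0|\le CL_1^{1/2}\log n$. By (10), if $C_2$ is large, every repair has larger area $\mathcal A$ than the old stretch.

The directions of the $z_i$ differ from that of $X'$ by $O(L_1/n)$. Since $\xi$ is smooth and homogeneous,
$$\sum_i\xi(z_i)-\xi(X')=\sum_i\big(\xi(z_i)-\nabla\xi(X')\cdot z_i\big)\le CL_1^3/n^2=C\log^{12}n .$$
By Lemma 3 and (6),
$$\sum_{\text{repairs }\gamma}W(\gamma)\ge e^{-C\log^{12}n}\sum_{X(\gamma)=X'}W(\gamma).\tag{23}$$

Repair all selected stretches, obtaining $G'$. The enclosed area does not decrease, so $G'$ is round. Every point of $G'$ lies within $O(L_1^{1/2}\log n)$ of $G$. In particular, Lemma 9 applies to $\Gamma(G')$ in every chart, with the original function $g$.

**Step 3: $G'$ has $U\le\beta$.** Suppose not. Choose a sector that meets the responsible facet or contains the responsible vertex, and work in its chart. In the case of a vertex, consider the facet below it. Let $b$ be the horizontal extent of the facet.

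Since $G'$ is within $O(L_1^{1/2}\log n)$ of $G$, it satisfies (17), with a larger constant, for pairs at horizontal distance at least $L_1$. Lemma 9(a) gives $b\le2L_1$.

The points over the facet are then within $O(L_1)$ of the sector, so only repairs made in this sector affect them. By (21) and (22), they all satisfy (17). Lemma 9 now gives $b\le L$, and a chain over the facet with energy at least $(\beta/3-O(\varepsilon))\log n$.

This chain meets at most two adjacent stretches. By (21) and (22), $\zeta$ varies by $O(n^{1/3})$ over horizontal distance $L$ in a repaired stretch. If the chain lies entirely in repaired stretches, its energy is therefore $O(1)$.

Otherwise, move any of its points that lie in a repaired stretch to the common endpoint of the two stretches. This does not increase any horizontal increment, and it changes each increment of $\zeta$ by $O(n^{1/3})$. The resulting chain lies in unselected stretches of $G$, within $O(L_1)$ of the sector. By Step 1, it is not heavy.

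In both cases the original chain has $\sqrt{\mathcal E}\le\sqrt{I\log n}+O(1)$. Since $I=(\beta-\eta)/3$, this is a contradiction.

**Step 4: counting.** The *skeleton* of $G$ consists of the list of endpoints and charts of its selected stretches, together with the part of $G$ outside those stretches. For each skeleton that occurs, fix one $G$ that has it, and form all its repaired graphs $G'$.

The estimate (13) applies to each replacement in turn. Indeed, other replacements in the same sector stay in their own diamonds, and those in other sectors are far away. By (13) and (23), the total weight of these $G'$ is at least $e^{-Cm\log^{12}n}$ times the total weight of all the representatives with that skeleton.

A graph $G'$, together with the list of endpoints and charts, determines the skeleton. There are at most $n^{Cm}$ such lists. Each shape has at most $Cn^2$ round representatives. Summing over skeletons and using (12) and Step 3, we obtain
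$$P_n(U\le\beta)\ge e^{-Cm\log^{12}n}\,P_n(\mathcal G)\ge\exp\big(-n^{(1-\beta)/3+2\eta}\big).$$

Since $\eta$ was arbitrary here and in Section 7, the Theorem follows. ∎
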